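\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\hJ}{\widehat J}
\newcommand{\hR}{\widehat R}
\newcommand{\hT}{\widehat T}
\newcommand{\hW}{\widehat W}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
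\numberwithin{equation}{section}

\title[Convergence and factorial growth in FJRW theory]{Convergence and factorial growth in Fan--Jarvis--Ruan--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the potentials of the algebraic FJRW theory of an arbitrary Landau--Ginzburg pair converge in all genera on a common domain, where the genus $g$ potential grows at most like $(2g)!$. Broad insertions are allowed, and no semi-simplicity, concavity or mirror theorem is assumed. The correlators are dominated by those of one semi-simple cohomological field theory of rank one, which we estimate with a cut-and-join equation. The same equation gives the factorial bound for topological recursion on irregular spectral curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Growth of correlators}

A cohomological field theory (CohFT) $\Omega$, with a chosen basis of its state space, has correlators and potentials
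\begin{equation}
\begin{split}
\langle\tau_{k_1}(v_1)\cdots\tau_{k_n}(v_n)\rangle_g&=\int_{\Mb_{g,n}}\Omega_{g,n}(v_1,\dots,v_n)\prod_{j=1}^n\psi_j^{k_j},\\
\mathcal F_g(\mathbf T)&=\sum_n\frac1{n!}\sum_{k_j,v_j}\langle\tau_{k_1}(v_1)\cdots\tau_{k_n}(v_n)\rangle_g\prod_{j=1}^nT^{v_j}_{k_j}.
\end{split}
\end{equation}
The axioms treat $\mathcal F_g$ as a formal series. For theories of geometric origin two analytic properties are expected. Each $\mathcal F_g$ should converge, and the growth in $g$ should be of order $(2g)!$, as predicted for closed strings by Shenker \cite{She}.

In the semi-simple case both questions can be approached through the Kontsevich--Witten tau-function. Coates and Iritani \cite{CI} showed that for generically semi-simple theories convergence in genus zero implies convergence in every genus. Borot, Eynard, and Giacchetto \cite{BEG} proved the $(2g)!$ bound for topological recursion on regular spectral curves with simple ramification. They point out that Witten's $r$-spin class, the basic example which is not semi-simple, calls for new techniques.

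The $r$-spin class belongs to a large family. Fan, Jarvis, and Ruan \cite{FJR} associate a CohFT, the FJRW theory, with a quasi-homogeneous isolated singularity $w$ and a group $G$ of its diagonal symmetries. The Landau--Ginzburg/Calabi--Yau correspondence involves analytic continuation of its potentials, so it presupposes their convergence. Convergence is known when a mirror theorem or a reconstruction theorem is available. This covers some simple elliptic singularities \cite{KS}, the invertible polynomials with maximal symmetry group treated in \cite{HLSW} (by Milanov's theorem \cite{Mil}), and the narrow genus zero functions computed in \cite{CIR,Gue}. To our knowledge, convergence for a general pair $(w,G)$ has been open even in genus zero. None of these results is uniform in the genus.

\subsection{Main statement}

Throughout the paper $m=2g-2+n>0$. We work with the algebraic FJRW theory of Kiem and Li \cite{KL2}, recalled in Section \ref{S3}, which is defined for all insertions. On narrow insertions it agrees with the theories of Fan--Jarvis--Ruan and Polishchuk--Vaintrob \cite{CLL}.

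\begin{theorem}\label{T1}
Let $(w,G)$ be a Landau--Ginzburg pair, and fix a basis of its state space. There is a constant $C$ such that for all $g$, $n$, $k_j$ and all basis vectors $v_j$
\begin{equation}
\left|\langle\tau_{k_1}(v_1)\cdots\tau_{k_n}(v_n)\rangle_g\right|\le\frac{C^m\,m!}{\prod_{j=1}^n(2k_j+1)!!}.
\end{equation}
\end{theorem}

For $w=x^r$ this answers the question of \cite{BEG} about $r$-spin intersection numbers. For $w=x^2$, the value $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$ shows that the factorials cannot be improved. Since $m!\le2^{2g+n}(2g)!\,n!$, summation over $n$ gives the following.

\begin{corollary}
There are $\epsilon,C>0$ such that all potentials of $(w,G)$ converge absolutely for $\sum_{k,v}|T_k^v|/(2k+1)!!\le\epsilon$, and on this domain
\begin{equation}
|\mathcal F_g(\mathbf T)|\le C^{g+1}(2g)!.
\end{equation}
In particular, the FJRW Frobenius manifold is analytic.
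\end{corollary}

If the state space has an odd part, the corollary refers to the series of absolute values of the coefficients.

We obtain Theorem \ref{T1} by comparing every FJRW theory with one semi-simple theory. Put $\kappa=\kappa_1+\kappa_2+\cdots$.

\begin{theorem}\label{T2}
There is a constant $C$, depending only on $(w,G)$ and the basis, such that for every product $\theta$ of Chern classes of nef vector bundles on $\Mb_{g,n}$
\begin{equation}
\left|\int_{\Mb_{g,n}}\Omega_{g,n}(v_1,\dots,v_n)\,\theta\right|\le C^m\int_{\Mb_{g,n}}e^{\kappa}\,\theta .
\end{equation}
In particular, $\theta$ can be any monomial in the $\psi$ and $\lambda$ classes.
\end{theorem}

The partition function of $e^\kappa$ is a generalized ancestor potential in the sense of Alexandrov \cite{A3}. He showed that the cubic cut-and-join operators of the Kontsevich--Witten and Br\'ezin--Gross--Witten tau-functions can be carried along the Givental orbit by conjugation. We keep track of the size of the coefficients in this conjugation. The cut-and-join equation then gives a factorial bound for all generalized ancestor potentials with exponentially bounded data (Theorem \ref{T3}).

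To prove Theorem \ref{T2} we bound the virtual cycle by the degree of a normal cone. An estimate of this kind was used by McLean \cite{McL} for genus zero Gromov--Witten invariants; see \cite{Zin,Iri} for related conjectures and results in that setting. We also use the positivity theorem of Fulton and Lazarsfeld \cite{FL}, MacPherson's graph construction \cite{Ful}, and the description of sections by their polar parts, as in \cite{ELSV}. Three further steps are needed.
\begin{enumerate}
\item The virtual cycle is localized by a cosection on a non-compact space. We remove the cosection with a torus action that preserves it. The outcome resembles Gu\'er\'e's limit formula \cite{Gue}, but it holds for every $w$.
\item The standard global resolutions of the obstruction theory have rank of order $m^2$, which is too large. We replace them by a flat \emph{bilinear} cover of rank $O(m)$.
\item Broad insertions are in general not algebraic classes. The Hodge--Riemann relations reduce them to algebraic intersection numbers on two copies of the moduli space.
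\end{enumerate}

\subsection{Open problems}

Our constants are far from optimal, and we say nothing about the singularities of the Borel transform. For broad insertions we do not compare the algebraic theory with the analytic one of \cite{FJR}. It would also be natural to extend Theorem \ref{T2} to hybrid phases of gauged linear sigma models.

\subsection{Conventions}

The letters $c$ and $C$ denote constants which may change from line to line. They never depend on $g$, $n$, the insertions, or $\theta$. Note that $g,n\le3m$. Chow groups have rational coefficients. We write $\PP(F)$ for the bundle of lines in $F$, and $s_j(F)$ for the complete symmetric function of degree $j$ in the Chern roots of $F$.

\subsection*{Organization of the paper}
Section \ref{S2} contains the cut-and-join estimate. Section \ref{S3} recalls FJRW theory, and Section \ref{S4} collects the inequalities for nef bundles that we need. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S5}.

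\section{Cut-and-join operators and factorial growth}\label{S2}

In this section we turn the cut-and-join description of \cite{A3} into an estimate.

\subsection{Generalized ancestor potentials}

Put $T_k=(2k+1)!!\,t_{2k+1}$. For odd $a>0$ let $\hJ_a=\partial/\partial t_a$ and $\hJ_{-a}=at_a$. By \cite{A1,A2}, the Kontsevich--Witten tau-function $\tau_1$ and the Br\'ezin--Gross--Witten tau-function $\tau_0$ are given by $\tau_\alpha=\exp(\hbar\hW_\alpha)\cdot1$, where
\begin{equation}\label{Wal}
(2\alpha+1)\hW_\alpha=\frac12\sum_{a>0}\ \sum_{b+b'=a-2\alpha-1}\hJ_{-a}:\!\hJ_b\hJ_{b'}\!:+\frac18\hJ_{-2\alpha-1}.
\end{equation}
All indices are odd, and the power of $\hbar$ is $m$. With $\deg t_a=a$, the coefficient of $\hbar^m$ in $\tau_\alpha$ is homogeneous of degree $(2\alpha+1)m$.

Take finitely many such factors, each with its own variables, and consider
\begin{equation}\label{Z}
Z=\hR\,\hT\cdot\prod_i\tau_{\alpha_i}(\hbar\sqrt{\Delta_i},\mathbf t^i),
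\end{equation}
\begin{equation*}
\hR=\exp\Big(\sum_{a+b>0}r_{ab}:\!\hJ_a\hJ_b\!:\Big),\qquad\hT=\exp\Big(\frac1\hbar\sum_{a\ge2\alpha+3}y_a\hJ_a\Big).
\end{equation*}
Here each index carries a label $i$, which we suppress, and $\alpha=\alpha_i$. Write
\begin{equation*}
\hR\hJ_a\hR^{-1}=\sum_{b\ge a}R_{ab}\hJ_b,\qquad\log Z=\sum_{m\ge1}\sum_{n\ge0}\frac{\hbar^m}{n!}\sum_{a_j} F_m(a_1,\dots,a_n)\,t_{a_1}\cdots t_{a_n}.
\end{equation*}

\begin{definition}
The potential \eqref{Z} has \emph{bounded data} if $|R_{ab}|\le c^{b-a}$ and $|y_a|\le c^a$ for some $c$.
\end{definition}

\subsection{The estimate}

\begin{theorem}\label{T3}
If $Z$ has bounded data, then $|F_m(a_1,\dots,a_n)|\le C^m\,m!$. This coefficient vanishes if $\sum a_j>3m$.
\end{theorem}

\begin{proof}
Assume first that $\hT=1$. Since $\hR\cdot1=1$, we have, as in \cite{A3},
\begin{equation}
Z=\exp(\hbar\hW)\cdot1,\qquad\hW=\hR\Big(\sum_i\sqrt{\Delta_i}\,\hW_{\alpha_i}\Big)\hR^{-1}.
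\end{equation}
Define the \emph{defect} of a monomial in the $\hJ_a$ as $3$ plus the sum of its indices. We claim that $\hW$ is a sum of normally ordered cubic and linear monomials of defects $\delta_0\ge0$, with coefficients at most $c^{\delta_0+1}$ in absolute value.

Indeed, the monomials of \eqref{Wal} have bounded coefficients and defect $0$ or $2$, and conjugation only raises indices. So a given monomial of defect $\delta_0$ arises by substitution in a number of ways which is polynomial in $\delta_0$. Restoring the normal order produces additional linear terms. Such a contraction occurs only when a negative index has been raised to a positive one. Both values are then at most $\delta_0$ in absolute value, so the number and the size of the contractions are also polynomial in $\delta_0$. This proves the claim, and we fix the constant $c$ in it.

For $A=(a_1,\dots,a_n)$ put $\delta=3m-\sum a_j$, and let $\varphi(i)=(i+1)^{-2}$. We show by induction on $m$ that $F_m(A)=0$ unless $n\le m+2$ and $\delta\ge0$, and that for a large constant $K$
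\begin{equation}\label{ind}
|F_m(A)|\le K^m(m+1)!\,\varphi(m)\,(2c)^\delta\varphi(\delta).
\end{equation}
The coefficients $F_1$ are those of the polynomial $\hW\cdot1$, which settles $m=1$.

For $m\ge2$ we use the cut-and-join equation $\partial_\hbar\log Z=Z^{-1}\hW\cdot Z$. Consider a monomial of $\hW$ with $p$ multiplications and $q$ derivatives, $p+q\le3$. It contributes to $mF_m(A)$ as follows.
\begin{itemize}
\item One removes $p$ entries of $A$, each weighted by its value.
\item One splits the derivatives into $s\ge1$ non-empty groups. These act on factors $F_{m_1},\dots,F_{m_s}$ with $\sum m_i=m-1$.
\item One distributes the remaining entries of $A$ among these factors.
\end{itemize}
If the factors have defects $\delta_1,\dots,\delta_s$, then $\delta=\delta_0+\dots+\delta_s\ge0$. Also $n\le p+\sum(m_i+2)-q\le m+2$. This proves the vanishing.

Now fix the $m_i$ and the $\delta_i$. The first step has total weight at most $(3m)^p$. The $i$th factor receives at most $m_i+1$ entries of $A$. By padding with dummy entries, there are at most $(m-1+s)!/\prod(m_i+1)!$ distributions. The sum of the indices in each group of derivatives is then determined, which leaves at most $C(3m)^{q-s}$ choices for them. We have
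\begin{equation*}
(3m)^{3-s}(m-1+s)!\le Cm\,(m+1)!,\qquad c^{\delta_0}\le C(2c)^{\delta_0}\varphi(\delta_0),
\end{equation*}
and $\sum_{i+j=l}\varphi(i)\varphi(j)\le C\varphi(l)$. Summing over the $m_i$ and $\delta_i$, we get \eqref{ind} with $CK^{m-1}$ in place of $K^m$, where $C$ does not depend on $K$. Any $K\ge C$ closes the induction. Since $\delta\le3m$, the theorem holds for $\hT=1$.

Consider a general $\hT$. The operator $\hR\hT\hR^{-1}$ is a translation with coefficients $|y'_a|\le C^a$. If $F^0_m$ denote the coefficients for $\hT=1$, then
\begin{equation}\label{shift}
F_m(A)=\sum_q\frac1{q!}\sum_{b_1,\dots,b_q}F^0_{m+q}(A,b_1,\dots,b_q)\,y'_{b_1}\cdots y'_{b_q}.
\end{equation}
By homogeneity of $\tau_\alpha$, the part of $\hT\cdot\prod\tau_{\alpha_i}$ of order $m$ in $\hbar$ and of order $q$ in the $y_a$ has degree at most $3m-2q$. This property survives the action of $\hR$ and the logarithm. Hence $\sum a_j\le3m$, and the terms of \eqref{shift} with $q>2m$ vanish. In the remaining terms $\sum b_j\le9m$, so there are at most $C^m$ of them. Finally, $(m+q)!/q!\le2^{3m}m!$.
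\end{proof}

\subsection{Two applications}

By \cite{MZ}, the partition function of the CohFT $e^\kappa$ is the translation of $\tau_1$ in which $T_k$ is shifted by $\hbar^{-1}[z^k]\,z(1-e^{-z/(1-z)})$. These data are bounded.

\begin{corollary}\label{Ckappa}
We have
\begin{equation}
\int_{\Mb_{g,n}}e^\kappa\prod_{j=1}^n\psi_j^{k_j}\le\frac{C^m\,m!}{\prod_j(2k_j+1)!!}.
\end{equation}
\end{corollary}

Consider next an analytic spectral curve with finitely many simple ramification points, each of Airy or Bessel type. Expand its differentials $\omega_{g,n}$ in the standard basis of differentials with polar part $a\zeta^{-a-1}d\zeta$ at one ramification point. By the graph expansion of \cite{DOSS,CN}, the generating function of the coefficients has the form \eqref{Z}, with $r_{ab}=0$ unless $a,b>0$. Up to elementary factors, $r_{ab}$ and $y_a$ are Taylor coefficients of $\omega_{0,2}$ and $\omega_{0,1}$. By Cauchy's inequalities the data are bounded, and the basis differentials are $O(c^a)$ on compact sets without ramification points.

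\begin{corollary}
For such a curve, regular or not, and for $n\ge1$, we have $|\omega_{g,n}|\le C^m\,m!$ when all arguments lie in a fixed compact set without ramification points.
\end{corollary}

\begin{remark}
The regular case is due to \cite{BEG}, and Corollary \ref{Ckappa} can also be deduced from Aggarwal's bound \cite{Agg}. The irregular case was left open in \cite{BEG}. Uniform estimates for the coefficients of $\tau_0$ itself were obtained in \cite{GNYZ}.
\end{remark}

\section{FJRW theory}\label{S3}

Here we recall the definitions in the form that we use. We follow \cite{FJR,PV,KL2,CKL2}.

\subsection{State space}

A \emph{Landau--Ginzburg pair} consists of a polynomial $w$ on $\CC^N$ and a group $G$. The polynomial is quasi-homogeneous of degree $d$ for positive integer weights $d_i$, with $q_i=d_i/d\le1/2$, and its only critical point is the origin. The group is a finite group of diagonal symmetries of $w$ containing $\mathrm{diag}(e^{2\pi\sqrt{-1}q_i})$. For $\gamma\in G$ let $w_\gamma$ be the restriction of $w$ to the fixed subspace $\CC^{N_\gamma}$. The state space is the sum of the spaces
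\begin{equation}
\mathcal H_\gamma=H^{N_\gamma}(\CC^{N_\gamma},\{\mathrm{Re}\,w_\gamma\gg0\};\CC)^G.
\end{equation}
The sector $\gamma$ is \emph{narrow} if $N_\gamma=0$, and \emph{broad} otherwise. In a broad sector the residue map identifies $\mathcal H_\gamma$ with the $G$-invariant primitive cohomology of the weighted projective hypersurface $w_\gamma=0$. In particular, $\mathcal H_\gamma=0$ if $N_\gamma=1$. A change of basis only changes $C$ in our theorems, so we use a basis of vectors of pure Hodge type in the $\mathcal H_\gamma$.

Fix basis vectors $v_j\in\mathcal H_{\gamma_j}$ for $j=1,\dots,n$, and put $M=\sum N_{\gamma_j}$. If $M>0$, let $Q$ be the hypersurface $\sum_jw_{\gamma_j}=0$ in the weighted projective stack of $\CC^M=\prod\CC^{N_{\gamma_j}}$. It is smooth of dimension $M-2$. The class $\eta=c_1(\cO_Q(1))$ is nef, and
\begin{equation}\label{volQ}
d^{-M}\le\int_Q\eta^{M-2}\le d.
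\end{equation}
Let $\cN=\cO_Q(-1)$, and let $\nu:\cN\to\CC^M$ be the weighted blow-down to the affine cone over $Q$. A coordinate of weight $d_i$ has degree $d_i$ along the fibres of $\cN$. If $M=0$, let $Q$ be a point and $\cN=0$.

The Thom--Sebastiani map embeds $\bigotimes\mathcal H_{\gamma_j}$ in $H^{M-2}_{\mathrm{prim}}(Q)$. We need two classical facts about it. First, it respects the Hodge structures up to a Tate twist \cite{Ste,SS}. Second, it is multiplicative, up to sign, for the Seifert forms \cite{Sak}. On monodromy invariant classes, the Seifert form is the intersection form of the hypersurface times a factor whose absolute value is bounded above and below in terms of $d$. Hence $v=v_1\otimes\dots\otimes v_n$ has pure Hodge type, and its Hodge norm satisfies
\begin{equation}\label{norm}
\|v\|^2=\Big|\int_Qv\,\bar v\Big|\le C^m.
\end{equation}

\subsection{Virtual cycle}\label{S32}

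Let $S$ be the moduli stack of rigidified $G$-spin curves of genus $g$ and type $(\gamma_1,\dots,\gamma_n)$. It is a smooth proper Deligne--Mumford stack with projective coarse space. The forgetful map $\st:S\to\Mb_{g,n}$ is flat and quasi-finite, of degree at most $C^m$.

Let $\pi:\cC\to S$ be the universal twisted curve, $\Sigma$ the divisor of markings, and $\Lambda=\omega_\pi(\Sigma)$. The line bundle $\Lambda$ is nef, and $\pi_*c_1(\Lambda)^{a+1}=\kappa_a$, with $\kappa_0=m$. The spin structure gives a bundle $L=L_1\oplus\dots\oplus L_N$ with $L_i^{|G|}\cong\Lambda^{q_i|G|}$. The rigidification identifies $\pi_*(L|_\Sigma)$ with the trivial bundle $\CC^M$.

Let $X\to S\times Q$ be the stack of pairs
\begin{equation}
(\rho,\lambda),\qquad\rho\in H^0(L),\quad\lambda\in\cN,\quad\rho|_\Sigma=\nu(\lambda).
\end{equation}
Choose a resolution $R\pi_*L=[A\to B]$ by vector bundles, split according to the index $i$, for which the restriction to $\Sigma$ is given by a surjection $A\to\CC^M$. Its kernel $A_0$ gives a resolution $R\pi_*L(-\Sigma)=[A_0\to B]$. Then $X$ is the zero locus of the tautological section of $B$ on the smooth stack $Y=A\times_{\CC^M}\cN$.

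Let $K_0\subset B|_X$ be the normal cone of $X$ in $Y$. The quotient
\begin{equation}
\mathfrak K=[K_0/A_0]\subset\mathfrak E|_X,\qquad\mathfrak E=[B/A_0],
\end{equation}
is the intrinsic normal cone of $X$ over $S\times\cN$ \cite{BF}. This embedding is independent of the resolution and commutes with smooth base change.

The derivative $\partial_iw(\rho)$ lies in $H^0(\Lambda\otimes L_i^{-1})=H^1(L_i(-\Sigma))^\vee$. These derivatives define a cosection $\sigma:B|_X\to\cO_X$, which vanishes on the support of $K_0$. Since $w$ has an isolated singularity, $\sigma$ is surjective outside the zero section $S\times Q\subset X$. The localized Gysin map of \cite{KL1} gives a class
\begin{equation}
[X]_\loc=0^!_{B,\sigma}[K_0]\in A_*(S\times Q),
\end{equation}
whose push-forward to $X$ is $0_B^![K_0]$.

\begin{theorem}[\cite{KL2,CKL2}]\label{TCKL}
The FJRW class $\Omega_{g,n}(v_1,\dots,v_n)$ is the push-forward of $v\cap[X]_\loc$ to $\Mb_{g,n}$, multiplied by a normalizing factor.
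\end{theorem}

The factor is made of a sign, a power of $|G|$, and the degree of $\st$. It depends on conventions, and we only use that its absolute value is at most $C^m$.

\section{Nef bundles}\label{S4}

In this section we prepare the inequalities from which Theorem \ref{T2} is assembled.

\subsection{Positive classes}

All proper stacks below are Deligne--Mumford with projective coarse spaces. We integrate classes pulled back from them over integral stacks which need not be proper. Such an integral is computed on a \emph{model} and divided by the degree of the model. A model is a smooth projective variety with a dominant generically finite rational map to the stack, on which all the maps involved are morphisms. Integrals over cycles are defined by linearity.

Let $f$ be a rational section of a bundle $F$. On a suitable model, $(f,1)$ spans a subbundle $\cO(-h_f)\subset F\oplus\cO$, where $h_f$ is the polar divisor of $f$. Denote the quotient by $\widetilde F$. If $F^\vee$ is nef, then so is $h_f$. If $F$ is nef, then so is $\widetilde F$. For a line bundle, $\widetilde F=F(h_f)$. The class of the zero section of $F\subset\PP(F\oplus\cO)$ pulls back to
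\begin{equation}\label{zero}
\ctop(\widetilde F)=\sum_i(-1)^ic_i(F^\vee)\,h_f^{\rk F-i}.
\end{equation}

We call a class \emph{positive} if it is a product of classes $c_j(F)$ and $s_j(F)$ of nef bundles. For divisor classes we write $D\preceq D'$ if $D'-D$ is the sum of an effective class and a nef class.

\begin{lemma}\label{Lpos}
Let $\Theta$ be a positive class on a projective variety $Z$.
\begin{enumerate}
\item We have $\int_Z\Theta\ge0$.
\item If $D\preceq D'$, then $\int_Z\Theta D\le\int_Z\Theta D'$.
\item If $\phi:F\to F'$ is a generically injective map of nef bundles, then
\begin{equation*}
\int_Z\Theta\,c_j(F)\le\int_Z\Theta\,c_j(F'),\qquad\int_Z\Theta\,s_j(F)\le\int_Z\Theta\,s_j(F').
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
We use the theorem of Fulton and Lazarsfeld \cite{FL}, \cite[Section 8.2]{Laz}: in a nef bundle of rank $r$, an irreducible cone of dimension $r$ has non-negative intersection number with the zero section.

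The class $s_j(F)$ is the push-forward of a power of the nef hyperplane class of $\PP(F^\vee\oplus\cO)$. The class $c_j(F)$ is the push-forward of $\ctop(F(1))$ from $Z\times\PP^{\rk F-j}$. So, after passing to a tower of projective bundles, we may assume that $\Theta=\ctop(F_0)$ with $F_0$ nef. The theorem applied to the zero section gives (1). Statement (2) follows from (1) on $Z$ and on the components of an effective divisor.

The dual of $\phi$ is a dominant map of total spaces. It does not increase polar divisors, and its general fibre is an affine linear space of dimension $a=\rk F'-\rk F$. Let $h'$ and $h$ be the hyperplane classes of its source and target. By (2),
\begin{equation}\label{dom}
\int_{F'^\vee}\Theta\,h'^{\,a+b}\ge\int_{F'^\vee}\Theta\,h'^{\,a}h^b=\int_{F^\vee}\Theta\,h^b.
\end{equation}
For $b=\rk F+j$ this is the inequality for $s_j$.

For $c_j$, blow up $Z$ so that the saturation $F_1$ of $\phi(F)$ is a subbundle of $F'$. Pass to $Z\times\PP^{\rk F'-j}$, and consider the subbundles
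\begin{equation*}
\{(\varepsilon f,\phi f,0)\}\subset F(1)\oplus F'(1)\oplus F_0,\qquad\varepsilon\ne0.
\end{equation*}
Each has intersection number $\int_Z\Theta\,c_j(F')$ with the zero section. Their limit at $\varepsilon=0$ is an effective sum of cones, one of which is $0\oplus F_1(1)\oplus0$. This cone contributes $\int_Z\Theta\,c_j(F\oplus F'/F_1)$, which is at least $\int_Z\Theta\,c_j(F)$ by (1). The other cones contribute non-negatively.
\end{proof}

\subsection{Degrees of normal cones}

Fix a positive class $\Theta$ on a proper stack, and let $F$ and $F'$ be bundles on this stack with nef duals. For a locally closed substack $Z\subset F$ put
\begin{equation}
\deg Z=\int_{[Z]}\frac{\Theta}{1-h},
\end{equation}
where $h$ is the hyperplane class of $\PP(F\oplus\cO)$. Components are counted with their multiplicities.

\begin{lemma}\label{Lbez}
Let $Z\subset F$ be smooth, and let $f:F\to F'$ be polynomial of degree at most $a\ge1$ along the fibres. Let $K\subset F\oplus F'$ be the normal cone of $Z_0=Z\cap f^{-1}(0)$ in $Z$. Then $\deg K\le a^{\dim Z}\deg Z$. If $Z_0$ is smooth, then $\deg Z_0\le\deg K$.
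\end{lemma}

\begin{proof}
On the graph of $f/\varepsilon$ over $Z$ the polar divisor is at most $ah$. By Lemma \ref{Lpos}(2), this graph has degree at most $a^{\dim Z}\deg Z$. As $\varepsilon\to0$, the closures of the graphs specialize to the closure of $[K]$ plus an effective cycle \cite[Remark 5.1.1]{Ful}. This proves the first statement. If $Z_0$ is smooth, then $K$ is a vector bundle over it, and the argument of \eqref{dom} applies.
\end{proof}

\subsection{Direct images}

The next lemma is a variant of the usual semipositivity theorems, cf.\ \cite{Kol}. We include a proof for twisted curves.

\begin{lemma}\label{Lnef}
Let $\mathcal G$ be a line bundle on $\cC$, some positive power of which is a positive power of $\Lambda$. Then $\pi_*(\Lambda\otimes\mathcal G)$ is a nef vector bundle.
\end{lemma}

\begin{proof}
By Serre duality $H^1(\Lambda\otimes\mathcal G)$ vanishes on every fibre. So the direct image is locally free and commutes with base change, and we may assume that the base is a smooth projective curve. It is enough to prove nefness after a twist by a line bundle $\mathcal A$ of degree one, because the twist becomes negligible on covers of large degree.

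Put $\mathcal G_1=\mathcal G\otimes\pi^*\mathcal A$. Since $\Lambda$ is nef and relatively ample, some power $\mathcal G_1^a$ with $a\ge2$ comes from a very ample bundle on the coarse surface. A general section of it vanishes on no component of a fibre, and it has simple zeros at smooth unmarked points of the generic fibre. Let $\pi_1:\cC_1\to\cC\to$ (base) be the family obtained by taking an $a$th root of this section, and let $\Lambda_1$ be its log dualizing sheaf. Then $\pi_*(\Lambda\otimes\mathcal G_1)$ is a direct summand of $\pi_{1*}\Lambda_1$.

After a finite base change, the coarse generic fibre of $\cC_1$ extends to a family $\cC_2$ of pointed nodal curves. The corresponding bundle $\pi_{2*}\Lambda_2$ is nef, being an extension of a trivial bundle by the Hodge bundle. The normalization of $\cC_2$, with its markings and the preimages of the generic nodes, is a canonical pair. Hence a local section of $\pi_{2*}\Lambda_2$ has no pole at the generic points of the fibres of $\cC_1$, where $\pi_1$ is smooth. As $\cC_1$ is Cohen--Macaulay, it is a local section of $\pi_{1*}\Lambda_1$. Thus $\pi_{1*}\Lambda_1$ contains a nef subsheaf of full rank, and on a curve this implies nefness.
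\end{proof}

\section{Domination of the virtual cycle}\label{S5}

In this section we prove Theorems \ref{T1} and \ref{T2}.

For $\ell\in\{1,2\}$ let $X_\ell$ be the $\ell$th fibre power of $X$ over $Q$. It has the description of Section \ref{S32}, with the base $\cS=S^\ell\times Q$, the disjoint union of $\ell$ universal curves, and the bundle $\cN^{\oplus\ell}$. We keep the notation of that section for these objects. Put
\begin{equation*}
\Theta=\theta^{\boxtimes\ell}\,\eta^p\quad(p\ge0),\qquad I(\theta)=\int_{\Mb_{g,n}}e^\kappa\,\theta.
\end{equation*}

\begin{proposition}\label{P}
We have $\big|\int_{[X_\ell]_\loc}\Theta\big|\le C^mI(\theta)^\ell$.
\end{proposition}

The proof takes Sections \ref{S51}--\ref{S54}. Fix an integer $e\ge2$ such that each $e/q_i$ is a multiple of $|G|$, and an integer $k>\max(e,2N+2)$. By Lemma \ref{Lnef} the bundles
\begin{equation}
E=(\pi_*\Lambda^e)^{\oplus N},\qquad U=\pi_*\Lambda^k,\qquad V=\bigoplus_{i=1}^NV_i,\quad V_i=\pi_*(\Lambda^{k+1}\otimes L_i^{-1}),
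\end{equation}
are nef. Their ranks are at most $cm$.

\subsection{Removing the cosection}\label{S51}

Let $\CC^*$ act trivially on $\cS$, with weight $d_i$ on $A_i$, with weight $1$ on $\cN$, and with weight $d_i-d$ on $B_i$. The tautological section is equivariant when $B_i$ has weight $d_i$, and a cone is invariant under dilations. So $K_0$ is invariant under our action. The cosection is invariant too, since $\partial_iw(\rho)$ has weight $d-d_i$. Therefore $0^!_{B,\sigma}[K_0]$ has an equivariant lift \cite{CKL1}
\begin{equation*}
[X_\ell]_\loc(t)\in A_*(\cS)[t],
\end{equation*}
whose value at $t=0$ is $[X_\ell]_\loc$.

Consider the map
\begin{equation*}
\phi:X_\ell\to E,\qquad(\rho,\lambda)\mapsto(\rho_1^{e/q_1},\dots,\rho_N^{e/q_N}).
\end{equation*}
It is equivariant when $E$ has weight $ed$. It is finite, because both sides are positively graded cones over $\cS$, and $\phi^{-1}(0)$ is supported on the zero section. Push the equivariant class forward to $X_\ell$, then to $E$, and restrict to the zero section. This gives
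\begin{equation}\label{equiv}
\ctop^{\CC^*}(E)\cap[X_\ell]_\loc(t)=\Phi(t),\qquad\Phi(t):=0_E^!\,\phi_*\,0_B^![K_0].
\end{equation}
The right-hand side does not involve $\sigma$. With $r=\rk E$, we obtain
\begin{equation}\label{coef}
\int_{[X_\ell]_\loc}\Theta=\sum_{j=0}^{\dim\cS}\frac{(-1)^j}{(ed)^{r+j}}\int\Theta\,s_j(E)\cap[t^{r+j}]\Phi(t).
\end{equation}

The coefficient $[t^l]\Phi$ is computed on the Borel approximation over $\cS\times\PP^l$, followed by the push-forward to $\cS$. There $t$ is the hyperplane class, and a bundle of weight $a$ is twisted by $\cO(a)$. Over an affine chart $\CC^l\subset\PP^l$ all spaces are products.

\subsection{A bilinear cover}

By Serre duality, $V^\vee=R^1\pi_*(L\otimes\Lambda^{-k}(-\Sigma))$, and the corresponding $H^0$ vanishes on every fibre. Multiplication by the tautological section $s\in U$ maps this complex to $R\pi_*L(-\Sigma)$. It defines a morphism over $\cS$,
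\begin{equation}
\mu:U\oplus V^\vee\longrightarrow\mathfrak E.
\end{equation}
Let $U^\circ\subset U$ be the open set of sections with only simple zeros, all at smooth unmarked points. It is dense in every fibre of $U$, since $\Lambda^k$ is very ample on the coarse curve.

\begin{lemma}\label{Lflat}
The morphism $\mu$ is flat, and the locus $s\in U^\circ$ is dense in each of its fibres.
\end{lemma}

\begin{proof}
Both sides are smooth over $\cS$. So it is enough to show that, for a fixed curve, the bilinear map
\begin{equation*}
H^0(\Lambda^k)\times H^1(L\otimes\Lambda^{-k}(-\Sigma))\longrightarrow H^1(L(-\Sigma))
\end{equation*}
has fibres of the expected dimension, with the stated density.

Suppose that $s$ vanishes identically on exactly the subcurve $\Gamma$, and let $b=\deg\Lambda|_\Gamma$. The cokernel of multiplication by $s$ is dual to the space of sections of $\Lambda\otimes L^\vee$ supported on $\Gamma$. Consider a normalized component of $\Gamma$, of genus $g'$ with $n'$ special points, and put $b'=2g'-2+n'\ge1$. On this component each $\Lambda\otimes L_i^{-1}$ has at most $b'+1\le2b'$ independent sections. So the cokernel has dimension at most $2Nb$.

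On the same component, the sections of $\Lambda^k$ vanishing at the special points form a space of dimension at least $kb'-n'+1-g'\ge(k-2)b'$. They extend by zero to the whole curve. So the condition $s|_\Gamma=0$ has codimension at least $(k-2)b$.

Since $k-2>2N$, the part of a fibre with $\Gamma\neq\emptyset$ has less than the expected dimension, and therefore contains no component of the fibre. The part with $\Gamma=\emptyset$ is an affine bundle, of the expected dimension, over an open subset of $H^0(\Lambda^k)$.
\end{proof}

Put $K=\mu^{-1}(\mathfrak K)\subset(U\oplus V^\vee)|_{X_\ell}$. The Gysin map of the zero section is the inverse of the flat pull-back, also for vector bundle stacks \cite{Kre}. Flat pull-backs compose, so
\begin{equation*}
0_B^![K_0]=0^!_{\mathfrak E}[\mathfrak K]=0^!_{U\oplus V^\vee}[K].
\end{equation*}
The same holds on the Borel approximations, if $U$ has weight $0$ and $V_i^\vee$ has weight $d_i-d$. Hence
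\begin{equation}\label{Phi}
\Phi(t)=0^!_{E\oplus U\oplus V^\vee}\,(\phi\times\mathrm{id})_*[K].
\end{equation}

\subsection{Polar parts}

We now describe $K$ by equations of bounded degree in $O(m)$ variables. Let $\cS'\to\cS$ be the fibre product of $km$ copies of each of the $\ell$ universal curves. Denote its points by $p_j$, $1\le j\le\ell km$, and put $P=\sum p_j$. A subscript $j$ on a bundle denotes its fibre at $p_j$. On $\cS'$ consider the bundle
\begin{equation}
\cE=\bigoplus_j\Lambda_j^{-k-1}\ \oplus\ \cO^{\ell n}\ \oplus\ \bigoplus_j(L\otimes\Lambda^{-k-1})_j\ \oplus\ \cN^{\oplus\ell},
\end{equation}
with fibre coordinates $(u_j,z_a,f_j,\lambda)$, where $a$ runs over the markings. Its dual is nef. Evaluation at the points $p_j$ and at the markings defines two maps on all of $\cE$:
\begin{equation}
\begin{split}
\partial_0&=\sum_ju_j\ev_{p_j}+\sum_az_a\ev_a\ \in(\pi_*\Lambda^{k+1})^\vee,\\
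\partial_1&=\sum_jf_j\ev_{p_j}+\sum_az_a\nu_a(\lambda)\ev_a\ \in V^\vee.
\end{split}
\end{equation}
Here $\Lambda$ is trivialized at the markings by the residue, and $\nu_a$ is the component of $\nu$ at the marking $a$. The map $\partial_0$ is linear, and $\partial_1$ has degree at most $d+1$.

Suppose that the $p_j$ are distinct, smooth and unmarked. By Serre duality, $\partial_0$ is then the connecting homomorphism of the inclusion $\Lambda^{-k}(-\Sigma)\subset\Lambda^{-k}(P)$. So the equation $\partial_0=0$ says that $u_j$ and $z_a$ are the polar parts and the values of a unique section $u\in H^0(\Lambda^{-k}(P))$. Similarly, $\partial_1=0$ says that $f_j$ and $z_a\nu_a(\lambda)$ are the polar parts and the values of a unique $f\in H^0(L\otimes\Lambda^{-k}(P))$. Both statements hold in families.

Let $Y'$ be the open part of $\{\partial_0=0\}$ where the $p_j$ are as above and $u$ trivializes $\Lambda^{-k}(P)$. Put $s=1/u$. Then $Y'$ is a vector bundle, with coordinates $(f_j,\lambda)$, over the \'etale cover of $U^\circ$ which labels the zeros of $s$. This cover has degree $((km)!)^\ell$, and $Y'$ is smooth. The substitution $\rho=sf$ identifies $Y'\cap\{\partial_1=0\}$ with the pull-back of $X_\ell$.

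This is the construction of Section \ref{S32} for the resolution
\begin{equation*}
R\pi_*L=\big[\pi_*(L|_{P+\Sigma})\longrightarrow R^1\pi_*L(-P-\Sigma)\big].
\end{equation*}
Its second term is identified with $V^\vee$ by $s$, and the resulting map $V^\vee\to\mathfrak E$ is $\mu$. Let $K'\subset\cE\oplus V^\vee$ be the normal cone of $\{\partial_1=0\}$ in $Y'$. We conclude that $K'$ is an \'etale cover of degree $((km)!)^\ell$ of $K|_{U^\circ}$. The latter is dense in $K$ by Lemma \ref{Lflat}.

\begin{lemma}\label{Ldeg}
We have $\deg K'\le C^m((km)!)^\ell\,I(\theta)^\ell$.
\end{lemma}

\begin{proof}
All dimensions are at most $cm$. Lemma \ref{Lbez}, applied to $\partial_0$ and then to $\partial_1$, gives
\begin{equation*}
\deg K'\le C^m\deg Y'\le C^m\deg\cE=C^m\int_{\cS'}\Theta\sum_is_i(\cE^\vee).
\end{equation*}
For each $j$, the bundle $\cE^\vee$ has $N+1$ Chern roots which are multiples of $c_1(\Lambda_j)$ with coefficients in $[0,k+1]$. At most two other roots equal $\eta$, and the rest vanish. So every monomial in these nef classes occurs with coefficient at most $C^m$. Using \eqref{volQ} and the bound for the degree of $\st$, we get
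\begin{equation*}
\deg K'\le C^m\int_{\cS'}\frac{\Theta}{(1-\eta)\prod_j(1-c_1(\Lambda_j))}\le C^m\Big(\int_{\Mb_{g,n}}\theta\,(m+\kappa)^{km}\Big)^\ell.
\end{equation*}
The expression $(m+\kappa)^{km}/(km)!$ is one term of $\exp(m+\kappa)$. By Lemma \ref{Lpos}(1) on fibre powers of the universal curve, $\theta$ pairs non-negatively with every monomial in the $\kappa_a$. The lemma follows.
\end{proof}

\subsection{Intersection with the zero section}\label{S54}

\begin{proof}[Proof of Proposition \ref{P}]
Fix a term of \eqref{coef}, with index $j_0$, and put $l=r+j_0\le cm$. On $\cS\times\PP^l$ the bundles
\begin{equation*}
E'=E\boxtimes\cO(ed),\qquad V'=\bigoplus_iV_i\boxtimes\cO(d-d_i)
\end{equation*}
are nef. On models of the components of $K'\times\CC^l$ we have tautological rational sections of $E'$, $U$ and $V'^\vee$. Let $\xi$ be the polar divisor of the last one; it is nef. By \eqref{Phi} and \eqref{zero}, the absolute value of our term is at most
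\begin{equation}\label{term}
\frac1{((km)!)^\ell}\sum_i\int_{[K'\times\CC^l]}\Theta\,s_{j_0}(E)\,\ctop(\widetilde{E'})\,\ctop(\widetilde U)\,c_i(V')\,\xi^{\rk V-i}.
\end{equation}
All integrands are positive classes.

Let $h$ be the polar divisor of the tautological section of $\cE\oplus V^\vee$, and put $H=h+t$. Call a nef divisor \emph{small} if it is $\preceq cH$. Call a nef bundle small if it has a generically injective map to a bundle of rank at most $cm$ which is filtered with small line bundles as quotients. By Lemma \ref{Lpos}, replacing a factor $c_i(F)$ or $s_i(F)$, with $F$ small, by $C^mH^i$ can only increase \eqref{term}. We check that $\xi$, $E$, $V'$, $\widetilde{E'}$ and $\widetilde U$ are small.

Comparison of polar divisors gives $\xi\preceq h+d\,t$. Next, $u_j$ is a non-zero regular section of $\Lambda_j^{-k-1}(h)$. If $D_j$ is its divisor, then
\begin{equation}
h=D_j+(k+1)c_1(\Lambda_j).
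\end{equation}
Hence $\Lambda_j$ is small, and $D_j\preceq h$. Moreover, the poles of $1/u_j$ and of $\rho(p_j)=f_j/u_j$ are bounded by $D_j$.

For a line bundle $\mathcal G$ on $\cC$, let $\mathcal P(\mathcal G)$ be the push-out of its sheaf of relative first principal parts along $\Omega_\pi\to\Lambda$. It is an extension
\begin{equation*}
0\to\mathcal G\otimes\Lambda\to\mathcal P(\mathcal G)\to\mathcal G\to0,
\end{equation*}
and the first jet is a map $\pi^*\pi_*\mathcal G\to\mathcal P(\mathcal G)$. Consider the evaluation maps
\begin{equation}\label{maps}
\pi_*\Lambda^e\to\bigoplus_j\Lambda_j^e,\qquad U\to\bigoplus_j\mathcal P(\Lambda^k)_j,\qquad V_i\to\bigoplus_j\mathcal P(\Lambda^{k+1}\otimes L_i^{-1})_j.
\end{equation}
At points of $K'$ we have $\cO(P)\cong\Lambda^k$. There the kernels consist of sections of $\Lambda^{e-k}$, $\Lambda^{-k}$ and $\Lambda^{1-k}\otimes L_i^{-1}$. These bundles have negative degree on every component, so the maps \eqref{maps} are generically injective. Hence $E$ and $V'$ are small.

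If a map $F\to F_1$ takes the chosen rational section of $F$ to that of $F_1$, it induces a map $\widetilde F\to\widetilde{F_1}$, which generically coincides with it. We apply this to each summand in the targets of \eqref{maps}.

For $E'$, the section of a summand is $\rho_i(p_j)^{e/q_i}$ times a regular section of $\cO(ed)$. Its poles are bounded by $(e/q_i)D_j$. So $\widetilde{E'}$ maps generically injectively to a sum of small line bundles.

For $U$, the first jet of $s$ at $p_j$ is the element $1/u_j$ of the subbundle $\Lambda_j^{k+1}$. So the corresponding summand of the target is an extension of $\Lambda_j^k$ by a nef line bundle of class $\preceq(k+1)c_1(\Lambda_j)+D_j=h$. Thus $\widetilde U$ is small as well.

It follows that \eqref{term} is at most
\begin{equation*}
\frac{C^m}{((km)!)^\ell}\int_{[K'\times\CC^l]}\frac{\Theta}{1-h-t}\le\frac{C^m\,2^{\dim K'+l}}{((km)!)^\ell}\deg K'.
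\end{equation*}
By Lemma \ref{Ldeg} this is at most $C^mI(\theta)^\ell$. The sum \eqref{coef} has at most $cm$ terms, which completes the proof.
\end{proof}

\subsection{Broad insertions}

\begin{proof}[Proof of Theorem \ref{T2}]
If $M=0$, the theorem follows from Theorem \ref{TCKL} and Proposition \ref{P} with $\ell=1$.

Let $M>0$, and let $\alpha\in H^*(Q,\mathbb Q)$ be the class of the push-forward of $\theta\cap[X]_\loc$. By Theorem \ref{TCKL} we have to bound $\int_Q\alpha\,v$. This number vanishes unless $M-2=2p$ and $\alpha\in H^{2p}(Q)$, which we now assume.

The primitive part $\alpha_0$ of $\alpha$ is a rational class of type $(p,p)$, and $\alpha-\alpha_0$ is a multiple of $\eta^p$. By the Hodge--Riemann relations and \eqref{volQ},
\begin{equation}\label{HR}
\|\alpha_0\|^2=\Big|\int_Q\alpha_0^2\Big|\le\Big|\int_Q\alpha^2\Big|+d^M\Big(\int_Q\alpha\,\eta^p\Big)^2.
\end{equation}
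The last term is at most $C^mI(\theta)^2$ by Proposition \ref{P} with $\ell=1$.

For the first term, note that the normal cone of $X\times X$ in $Y\times Y$ is $K_0\times K_0$. Formula \eqref{equiv} applies to this product, and the equivariant Euler class in it is not a zero divisor. Hence $[X\times X]_\loc=[X]_\loc\times[X]_\loc$. Localized virtual cycles commute with Gysin pull-backs \cite{KL1,CKL1}, and $Y$ is smooth over $Q$. So the pull-back of this class along the diagonal of $Q$ is $[X_2]_\loc$. Therefore
\begin{equation*}
\Big|\int_Q\alpha^2\Big|=\Big|\int_{[X_2]_\loc}\theta\boxtimes\theta\Big|\le C^mI(\theta)^2
\end{equation*}
by Proposition \ref{P} with $\ell=2$. Now \eqref{HR}, \eqref{norm} and the Cauchy--Schwarz inequality give
\begin{equation*}
\Big|\int_Q\alpha\,v\Big|\le\|\alpha_0\|\,\|v\|\le C^mI(\theta).\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
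The classes $\psi_j$ are nef. Apply Theorem \ref{T2} to $\theta=\prod\psi_j^{k_j}$, and then use Corollary \ref{Ckappa}.
\end{proof}

\begin{thebibliography}{DOSS14}

\bibitem[Agg21]{Agg} A. Aggarwal, \emph{Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials}, Invent. Math. 226 (2021).

\bibitem[Ale11]{A1} A. Alexandrov, \emph{Cut-and-join operator representation for Kontsevich--Witten tau-function}, Modern Phys. Lett. A 26 (2011).

\bibitem[Ale18]{A2} A. Alexandrov, \emph{Cut-and-join description of generalized Brezin--Gross--Witten model}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[Ale22]{A3} A. Alexandrov, \emph{Cut-and-join operators in cohomological field theory and topological recursion}, arXiv preprint, February 2022.

\bibitem[BF97]{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem[BEG24]{BEG} G. Borot, B. Eynard, and A. Giacchetto, \emph{The factorial growth of topological recursion}, arXiv:2409.17838.

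\bibitem[CKL17]{CKL1} H.-L. Chang, Y.-H. Kiem, and J. Li, \emph{Torus localization and wall crossing for cosection localized virtual cycles}, Adv. Math. 308 (2017).

\bibitem[CKL21]{CKL2} H.-L. Chang, Y.-H. Kiem, and J. Li, \emph{Algebraic virtual cycles for quantum singularity theories}, Comm. Anal. Geom. 29 (2021).

\bibitem[CLL15]{CLL} H.-L. Chang, J. Li, and W.-P. Li, \emph{Witten's top Chern class via cosection localization}, Invent. Math. 200 (2015).

\bibitem[CN19]{CN} L. Chekhov and P. Norbury, \emph{Topological recursion with hard edges}, Internat. J. Math. 30 (2019).

\bibitem[CIR14]{CIR} A. Chiodo, H. Iritani, and Y. Ruan, \emph{Landau--Ginzburg/Calabi--Yau correspondence, global mirror symmetry and Orlov equivalence}, Publ. Math. IH\'ES 119 (2014).

\bibitem[CI15]{CI} T. Coates and H. Iritani, \emph{On the convergence of Gromov--Witten potentials and Givental's formula}, Michigan Math. J. 64 (2015).

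\bibitem[DOSS14]{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin, and L. Spitz, \emph{Identification of the Givental formula with the spectral curve topological recursion procedure}, Comm. Math. Phys. 328 (2014).

\bibitem[ELSV01]{ELSV} T. Ekedahl, S. Lando, M. Shapiro, and A. Vainshtein, \emph{Hurwitz numbers and intersections on moduli spaces of curves}, Invent. Math. 146 (2001).

\bibitem[FJR13]{FJR} H. Fan, T. Jarvis, and Y. Ruan, \emph{The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).

\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[FL83]{FL} W. Fulton and R. Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. 118 (1983).

\bibitem[Gu\'e16]{Gue} J. Gu\'er\'e, \emph{A Landau--Ginzburg mirror theorem without concavity}, Duke Math. J. 165 (2016).

\bibitem[GNYZ24]{GNYZ} J. Guo, P. Norbury, D. Yang, and D. Zagier, \emph{Combinatorics and large genus asymptotics of the Br\'ezin--Gross--Witten numbers}, arXiv preprint, 2024.

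\bibitem[HLSW22]{HLSW} W. He, S. Li, Y. Shen, and R. Webb, \emph{Landau--Ginzburg mirror symmetry conjecture}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Iri26]{Iri} H. Iritani, \emph{Convergence of Gromov--Witten potentials by localization}, arXiv:2611.41362.

\bibitem[KL13]{KL1} Y.-H. Kiem and J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem[KL20]{KL2} Y.-H. Kiem and J. Li, \emph{Quantum singularity theory via cosection localization}, J. Reine Angew. Math. 766 (2020).

\bibitem[Kol90]{Kol} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).

\bibitem[KS11]{KS} M. Krawitz and Y. Shen, \emph{Landau--Ginzburg/Calabi--Yau correspondence of all genera for elliptic orbifold $\PP^1$}, arXiv:1106.6270.

\bibitem[Kre99]{Kre} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math. 138 (1999).

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

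\bibitem[MZ00]{MZ} Yu. Manin and P. Zograf, \emph{Invertible cohomological field theories and Weil--Petersson volumes}, Ann. Inst. Fourier 50 (2000).

\bibitem[McL26]{McL} M. McLean, \emph{Bounds for genus zero Gromov--Witten invariants}, arXiv:2606.16997.

\bibitem[Mil14]{Mil} T. Milanov, \emph{Analyticity of the total ancestor potential in singularity theory}, Adv. Math. 255 (2014).

\bibitem[PV16]{PV} A. Polishchuk and A. Vaintrob, \emph{Matrix factorizations and cohomological field theories}, J. Reine Angew. Math. 714 (2016).

\bibitem[Sak74]{Sak} K. Sakamoto, \emph{The Seifert matrices of Milnor fiberings defined by holomorphic functions}, J. Math. Soc. Japan 26 (1974).

\bibitem[SS85]{SS} J. Scherk and J. Steenbrink, \emph{On the mixed Hodge structure on the cohomology of the Milnor fibre}, Math. Ann. 271 (1985).

\bibitem[She91]{She} S. Shenker, \emph{The strength of nonperturbative effects in string theory}, in: Random surfaces and quantum gravity, Plenum, 1991.

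\bibitem[Ste77]{Ste} J. Steenbrink, \emph{Intersection form for quasi-homogeneous singularities}, Compositio Math. 34 (1977).

\bibitem[Zin16]{Zin} A. Zinger, \emph{Some conjectures on the asymptotic behavior of Gromov--Witten invariants}, arXiv:1610.02971.

\end{thebibliography}

\end{document}
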